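\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Truncations of diophantine sets in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotic number of residues modulo $t^n$ of any
diophantine subset of $\F_q[[t]]^m$, in every characteristic $p$ and
without resolution of singularities. This is the function field
analogue of theorems of Oesterl\'e and Veys. The growth exponent is the
Hausdorff dimension. For images of $d$-dimensional varieties, its
possible values are exactly the sums of at most $d$ non-positive powers
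of $p$. For images of integral points we obtain a power saving error
term, from a version of Greenberg's theorem with parameters.
\end{abstract}
\maketitle

\section{Introduction}
Let $\F_q$ be a finite field of characteristic $p$, and put
$\OO=\F_q[[t]]$ and $K=\F_q((t))$. A subset $S$ of $K^m$ is called
diophantine if there are polynomials $f_1,\ldots,f_l$ over $K$ such that
$$S=\{y\in K^m\,|\,f_1(y,x)=\ldots=f_l(y,x)=0\ \mbox{for some}\ x\in K^s\}\,.$$
If $S$ is contained in $\OO^m$, its elements are arcs in affine space,
and we can truncate them. We write $N_n(S)$ for the cardinality of the
image of $S$ in $(\OO/t^n)^m$, and we consider the Poincar\'e series
$$P_S(T)=\sum_{n\geq 0}N_n(S)T^n\,.$$
For instance, if $S$ is the image of a polynomial map
$\OO^d\rightarrow\OO^m$ with coefficients in $\OO$, then $N_n(S)$ is the
number of values of this map modulo $t^n$.

Over $\Z_p$, the corresponding numbers are well understood. For the set
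of integral points of a variety of dimension $d$, Serre \cite{Serre}
proved that $N_n=O(p^{dn})$, and Oesterl\'e \cite{Oes} showed that
$N_n/p^{dn}$ converges. Veys \cite{Veys} extended this to subanalytic
sets, and thus to all diophantine sets. Denef \cite{Denef} proved the
rationality of the Poincar\'e series. The treatment of projections in
these works depends on quantifier elimination.

Over $K$, such methods apply when the equations are fixed and $p$ is
large enough; see \cite{Ng1}. For a fixed $p$, even the rationality of
Igusa's zeta function is open \cite{Ng2}. Denef and Loeser \cite{DL}
point out that resolution of singularities would settle Igusa's problem,
but that the series of liftable truncations calls for new ideas, since
no quantifier elimination is available. As far as we know, not even the
order of magnitude of $N_n(S)$ had been determined for general
diophantine sets. The $p$-adic statement is certainly false: the set of
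$p$-th powers in $\OO$ has $N_n=q^{\lceil n/p\rceil}$. Images of
additive polynomials were described by van den Dries and Kuhlmann
\cite{DK}. The closest general result is Anscombe's local description of
existentially definable sets in henselian fields \cite{Ans}. It uses the
$\lambda$-functions familiar from the theory of separably closed fields
\cite{Delon}, and so shall we.

In this paper, we solve the problem of the asymptotic behaviour of
$N_n(S)$, for all diophantine sets and all $p$. If $S\subset\OO^m$ is the
non-empty image of the rational points of a variety of dimension $d$, we
prove that
$$N_n(S)\sim c(n)\,q^{\alpha n}\,,\qquad
\alpha=p^{-e_1}+\ldots+p^{-e_r}\,,\qquad r\leq d\,,\quad e_i\in\N\,,$$
where $c$ is a positive function with period a power of $p$. The number
$\alpha$ is the Hausdorff dimension of $S$, and every $\alpha\leq m$ of
this form occurs. So an arbitrary morphism produces the same dimensions
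as an additive map in the same number of variables. If $S$ is an image of
integral points, the error is $O(q^{(\alpha-\eta)n})$ for some $\eta>0$.
In that case $P_S(T)$ continues meromorphically beyond its circle of
convergence, with simple poles on that circle. We do not prove that
$P_S(T)$ is rational.

Sections 2 and 3 collect preliminaries on Frobenius coordinates and on
truncations, and Section 4 treats the additive examples. The dimension
formula and the asymptotic formula are proved in Section 5. In Section 6,
we prove an approximation theorem with parameters and deduce the error
term. Section 7 gives two applications to diophantine definitions.

\section{Frobenius coordinates}
A variety is a reduced and separated $K$-scheme of finite type. We put
$|x|=q^{-\ord x}$ on $K$. The order of a tuple is the least order of its
entries, and $x\equiv x'$ mod $t^n$ means $\ord(x-x')\geq n$. Sets of
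rational points carry the $t$-adic topology. If $R$ is a ring and $Q$ is
a power of $p$, we write $R^{(Q)}$ for the subring of $Q$-th powers, and
$R^Q$ for the Cartesian power. The letter $C$ denotes a positive integer
depending only on the varieties and equations under consideration. It
may change from one occurrence to the next.

We use three standard facts. A smooth morphism is open on $K$-points. A
non-empty open set of $K$-points of a smooth irreducible variety is
Zariski dense. A variety whose $K$-points are Zariski dense has a dense
smooth locus. We also use Greenberg's theorem \cite{Gr}: for each finite
tuple $f$ of polynomials in $\OO[x_1,\ldots,x_s]$, there is a $C$ such
that, for all $n\geq 1$, every $x\in\OO^s$ with $\ord f(x)\geq Cn$ is
congruent modulo $t^n$ to a zero of $f$.

Let $e\in\N$ and $Q=p^e$. The polynomial map
$$\Lambda_e:K^Q\rightarrow K:(x_0,\ldots,x_{Q-1})\mapsto
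\sum_{j=0}^{Q-1}t^jx_j^Q$$
is an additive bijection, which takes $\OO^Q$ onto $\OO$. We denote its
inverse by $\lambda_e$, and we apply both maps to tuples entry by entry.
Up to the order of the coordinates,
$\lambda_{e+k}=\lambda_k\circ\lambda_e$. Since
$\ord\Lambda_e(x)=\min_j(j+Q\ord x_j)$, we have
\begin{equation}\label{holder}
q^{-Q}|\lambda_ey|^Q\leq|y|\leq|\lambda_ey|^Q\,.
\end{equation}
For $0\leq a<Q$, let $\sigma_a$ be the linear automorphism of $K^{mQ}$
that multiplies the coordinates of index $j\geq a$ by $t$, in each of the
$m$ blocks.

\begin{lemma}\label{transform}
For every subset $S$ of $\OO^m$,
$$N_{Qn+a}(S)=N_{n+1}(\sigma_a\lambda_eS)\,.$$
\end{lemma}
\begin{proof}
The order of $\Lambda_e(x)$ is at least $Qn+a$ if and only if
$\ord x_j\geq n+1$ for $j<a$, and $\ord x_j\geq n$ for $j\geq a$.
\end{proof}

The maps $\lambda_e$ become algebraic on a tower of varieties, which is
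Kato's relative perfection \cite{Kato}. Let $X$ be an irreducible affine
variety with an \'etale morphism $u:X\rightarrow\A^d_K$. We call such an
$X$ a chart of dimension $d$. Let $X_e$ be the base change of $X$ along
$\Lambda_e:\A^{dQ}_K\rightarrow\A^d_K$.

\begin{lemma}\label{tower}
The variety $X_e$ is a chart of dimension $dQ$, and the map
$X_e(K)\rightarrow X(K)$ is bijective. The pull-back to $X_e$ of any
regular function on $X$ has the form $\sum_{j<Q}t^jf_j^Q$, with $f_j$
regular on $X_e$.
\end{lemma}
\begin{proof}
Over an algebraic closure of $K$, the morphism $\Lambda_e$ is a linear
surjection followed by the $Q$-th power map on the coordinates. Hence
$X_e\rightarrow X$ is flat and surjective with irreducible fibers, and
$X_e$ is irreducible. It is \'etale over $\A^{dQ}_K$. The statement on
points holds because it holds for $\Lambda_e$.

As $u$ is \'etale, the coordinate ring $K[X]$ is generated by $K[u]$ and
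$K[X]^{(Q)}$. An element of $K[u]$ pulls back to a polynomial in the
$Q$-th powers of the coordinates on $\A^{dQ}_K$. Expanding its
coefficients in the basis $1,t,\ldots,t^{Q-1}$ of $K$ over $K^{(Q)}$
gives the last assertion.
\end{proof}

Let $F_e$ be the function field of $X_e$, and let $\FF$ be the union of
the fields $F_e$. It is separable over $K$, so $t$ is not a $p$-th power
in $\FF$. Applying Lemma \ref{tower} to all the $X_k$, we see that
$1,t,\ldots,t^{Q-1}$ is a basis of $\FF$ over $\FF^{(Q)}$. So $\lambda_e$
is also defined on $\FF$. It is additive, it satisfies
$\lambda_e(h^Qg)=h\lambda_e(g)$, and if $P$ is a polynomial over $K$ and
$b$ is a tuple in $\FF$, the entries of $\lambda_e(P(b))$ belong to
$K[\lambda_eb]$. The entries of $b$ belong to $K[\lambda_eb]$ as well.

\section{Counting truncations}
In this section, $Z$ is a closed subvariety of $\A^M_K$. The first lemma
is the analogue of the bound of Serre and Oesterl\'e \cite{Serre,Oes}.
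We give a short proof that works over $K$.

\begin{lemma}\label{serre}
Suppose that $\dim Z\leq D$. For $0\leq b\leq n$, the points of $Z(K)$
in a ball $z+t^b\OO^M$ lie in at most $Cq^{D(n-b)}$ classes modulo $t^n$.
\end{lemma}
\begin{proof}
We may assume that $Z$ is irreducible of dimension $D$. Let
$z_1,\ldots,z_M$ be the coordinate functions on $Z$, and let
$B=a+t^n\OO^M$ be a class that meets $Z(K)$. The functions
$\xi_i=(z_i-a_i)/t^n$ generate an $\OO$-subalgebra $R$ of $K(Z)$, which
admits an $\OO$-homomorphism to $\OO$. So $R/tR$ is not zero, and by
flatness it has pure dimension $D$. Choose a minimal prime $\mathfrak{p}$
of $tR$, and a set $I$ of $D$ indices such that the $\xi_i$, $i\in I$,
are algebraically independent over $\F_q$ modulo $\mathfrak{p}$. Let $V$
be a valuation ring of $K(Z)$ dominating $R_{\mathfrak{p}}$.

The tuple $z_I=(z_i)_{i\in I}$ is then algebraically independent over
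$K$, and $V$ induces on $K(z_I)$ the Gauss valuation of the ball
$a_I+t^n\OO^D$. Moreover, $V$ determines $B$, since it contains all the
$\xi_i$ and $V\cap K=\OO$. For a given $I$, there are $q^{D(n-b)}$
possibilities for the Gauss valuation, and each of them has at most
$[K(Z):K(z_I)]$ extensions to $K(Z)$.
\end{proof}

Let $Z'$ be a closed subvariety of $Z$, and let $b\geq 1$. We say that a
point of $Z(K)\cap\OO^M$ is $b$-far from $Z'$ if it is not congruent
modulo $t^b$ to any point of $Z'(K)$.

\begin{lemma}\label{hensel}
Suppose that $Z\setminus Z'$ is smooth of pure dimension $D$. There is a
$C$ such that, if $z$ is $b$-far from $Z'$ and $n\geq Cb$, the set
$Z(K)\cap(z+t^n\OO^M)$ is isometric to $t^n\OO^D$.
\end{lemma}
\begin{proof}
We can cover $Z\setminus Z'$ by finitely many open sets $gJ\neq 0$, where
$Z$ is defined on $g\neq 0$ by a tuple $f$ of $M-D$ polynomials, and $J$
is a maximal minor of the Jacobian matrix of $f$. We take $f$ and $g$
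with coefficients in $\OO$. Apply Greenberg's theorem to the equations
of $Z$ together with all the products $gJ$. It shows that
$\ord(gJ)(z)<Cb$ for one of these products. In particular, $g$ has no
zero in $z+t^n\OO^M$.

Let $J_0$ be a square submatrix of maximal size of the Jacobian matrix of
$f$ at $z$, whose determinant has minimal order. This order is less than
$n$. Splitting the variables accordingly, we get from Cramer's rule
$$t^{-n}J_0^{-1}f(z+t^n\xi)=\xi'+B\xi''+tP(\xi',\xi'')\,,$$
where the matrix $B$ and the polynomials $P$ have coefficients in $\OO$.
For each $\xi''\in\OO^D$, this expression has a unique zero
$\xi'\in\OO^{M-D}$, and $\xi'$ is a $1$-Lipschitz function of $\xi''$.
\end{proof}

We call a subset $A$ of $Z(K)\cap\OO^M$ saturated away from $Z'$ if there
is a $C$ with the following property: whenever $z\in A$ is $b$-far from
$Z'$, all points of $Z(K)$ congruent to $z$ modulo $t^{Cb}$ belong to
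$A$. This property is preserved if we enlarge $Z'$.

\begin{lemma}\label{limit}
Suppose that $Z$ has dimension $D$ and a dense smooth locus. For every
subset $A$ of $Z(K)\cap\OO^M$, the sequence $q^{-Dn}N_n(A)$ has a finite
limit $\mu$. If $A$ is saturated away from a closed subvariety of
dimension less than $D$, then $q^{-Dn}N_n(A)=\mu+O(q^{-\eta n})$ for some
$\eta>0$.
\end{lemma}
\begin{proof}
Choose $Z'$ of dimension less than $D$ as in Lemma \ref{hensel}. In the
saturated case, we take it so large that $A$ is saturated away from $Z'$.
Let $A_b$ be the set of points of $A$ that are $b$-far from $Z'$. By
Lemma \ref{serre} for $Z'$, the other points of $A$ lie in at most
$Cq^{(D-1)b}$ classes modulo $t^b$. By Lemma \ref{serre} for $Z$,
\begin{equation}\label{tail}
0\leq q^{-Dn}N_n(A)-q^{-Dn}N_n(A_b)\leq Cq^{-b}\qquad(n\geq b)\,.
\end{equation}
For $n\geq Cb$, a class modulo $t^n$ that meets $A_b$ contains exactly
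$q^D$ classes modulo $t^{n+1}$ that meet $Z(K)$, by Lemma \ref{hensel}.
So $q^{-Dn}N_n(A_b)$ is non-increasing in this range, and it converges.
Since $b$ is arbitrary, (\ref{tail}) gives the first assertion. In the
saturated case, $q^{-Dn}N_n(A_b)$ is constant for $n\geq Cb$, and we
obtain the second assertion by taking $b=\lfloor n/C\rfloor$.
\end{proof}

\section{Additive maps}\label{additive}
Let $\mathcal{E}_d$ be the set of numbers
$$\alpha=p^{-e_1}+\ldots+p^{-e_r}\,,\qquad 0\leq r\leq d\,,\quad
0\leq e_1\leq\ldots\leq e_r\,.$$
Carrying in base $p$ decreases the number of terms. So a non-negative
element of $\Z[1/p]$ belongs to $\mathcal{E}_d$ if and only if its
integer part, plus the sum of the base $p$ digits of its fractional part,
is at most $d$.

Suppose that $\alpha\leq m$. We can choose pairwise disjoint progressions
$$\{j_i\}\times(a_i+p^{e_i}\N)\subset\{1,\ldots,m\}\times\N\,,\qquad
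0\leq a_i<p^{e_i}\,,$$
one after the other. Indeed, the first $i-1$ of them form a union of
classes modulo $p^{e_i}$, of total density less than $m$, so some class
is still free. Let $\varepsilon_1,\ldots,\varepsilon_m$ be the standard
basis of $K^m$, and put
$$\varphi(x_1,\ldots,x_d)=\sum_{i=1}^rt^{a_i}x_i^{p^{e_i}}
\varepsilon_{j_i}\,.$$
The set $S=\varphi(\OO^d)$ consists of all tuples of power series
supported on our progressions. Hence
\begin{equation}\label{addcount}
\log_qN_n(S)=\sum_{i=1}^r\left\lceil\frac{n-a_i}{p^{e_i}}\right\rceil\,,
\end{equation}
which differs from $\alpha n$ by a periodic function.

The exponent is not a geometric invariant of the map. The polynomials
$x_1^p+x_2^p$ and $x_1^p+tx_2^p$ differ by a linear substitution over
$K(t^{1/p})$, but their exponents are $1/p$ and $2/p$.

\section{General results}
We now show that the numbers $\alpha$ of the previous section govern
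arbitrary morphisms.

\begin{theorem}\label{rank}
Let $X$ be a chart of dimension $d$, and let
$\varphi:X\rightarrow\A^m_K$ be a morphism. There is an
$\alpha\in\mathcal{E}_d$ with the following property. For every
sufficiently large $e$, there is an irreducible closed subvariety $Z$ of
$\A_K^{mp^e}$, of dimension $\alpha p^e$ and with a dense smooth locus
$Z^{sm}$, such that
\begin{itemize}
\item $\lambda_e\varphi(X(K))$ is contained in $Z(K)$,
\item for each non-empty open subset $U$ of $X(K)$, the set
$\lambda_e\varphi(U)$ contains a non-empty open subset of $Z^{sm}(K)$.
\end{itemize}
\end{theorem}
\begin{proof}
We work in the field $\FF$ of Section 2. Call a finite tuple $b$ in $\FF$
free if, for every $e$, the entries of $\lambda_eb$ are algebraically
independent over $K$. The tuple $u$ of \'etale coordinates is free, since
$\lambda_eu$ is the tuple of \'etale coordinates on $X_e$.

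\begin{lemma}\label{free}
\emph{(1)} If $b$ is free, and $H\subset\FF$ is a finite separable
extension of $K(b)$, then every separating transcendence basis of $H/K$
is free.

\emph{(2)} If a concatenation $(w,z)$ is free, then so is
$(\lambda_1w,z)$.
\end{lemma}
\begin{proof}[Proof of the lemma]
(1) Let $b'$ be any separating transcendence basis of $H/K$. Every
element of $H$ is a finite sum of terms $P(b')h^{p^e}$, with $P$ a
polynomial over $K$ and $h\in H$. So the field generated over $K$ by
$\lambda_e(H)$ is equal to $H(\lambda_eb')$, and it is algebraic over
$K(\lambda_eb')$. Its transcendence degree does not depend on $b'$.
Taking $b'=b$, we see that it is equal to the length of $\lambda_eb$,
which is also the length of $\lambda_eb'$.

(2) The entries of $(\lambda_{e+1}w,\lambda_{e+1}z)$ are algebraically
independent. The entries of $\lambda_ez$ are non-constant polynomials in
pairwise disjoint sets of entries of $\lambda_{e+1}z$. So the entries of
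$(\lambda_{e+1}w,\lambda_ez)$ are algebraically independent.
\end{proof}

Regard $\varphi$ as a tuple in $F_0=K(X)$, and put
$y_e=\lambda_e\varphi$. We construct fields $H_e$, finitely generated
over $K$, subtuples $w_e$ of $y_e$, and subtuples $z_e$ of $u$, such that
\begin{itemize}
\item[(i)] $F_0(y_e)\subset H_e\subset F_e$,
\item[(ii)] $(w_e,z_e)$ is a free separating transcendence basis of
$H_e/K$,
\item[(iii)] in $\Omega_{H_e/K}$, the differentials $dy_e$ lie in the
span of the $dw_e$.
\end{itemize}
Recall that, in a finitely generated separable extension, a tuple is a
separating transcendence basis if and only if its differentials form a
basis of the module of differentials.

Put $H_0=F_0$. Choose $w_0$ such that $dw_0$ is a basis of the span of
$dy_0$, and choose $z_0$ such that $(dw_0,dz_0)$ is a basis of
$\Omega_{H_0/K}$. By Lemma \ref{free}(1), the tuple $(w_0,z_0)$ is free.
Let $r_0$ be the length of $w_0$.

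Suppose that step $e$ has been completed, and put
$$H_{e+1}=H_e(\lambda_1w_e)\subset F_{e+1}\,.$$
By (ii), the tuple $(w_e,z_e)$ is a $p$-basis of $H_e$ over
$KH_e^{(p)}$. By (iii), the partial derivatives of an entry $g$ of $y_e$
with respect to $z_e$ vanish. So $g$ is a finite sum of terms
$P(w_e)h^p$, with $P$ a polynomial over $K$ and $h\in H_e$. It follows
that the entries of $\lambda_1g$ lie in $H_{e+1}$, which proves (i) for
$e+1$.

The field $H_{e+1}$ is finite and separable over $K(\lambda_1w_e,z_e)$,
and $(\lambda_1w_e,z_e)$ is free by Lemma \ref{free}(2). Furthermore,
$\lambda_1w_e$ is a subtuple of $y_{e+1}$. We define $w_{e+1}$ by adding
to it $r_{e+1}$ further entries of $y_{e+1}$, in such a way that
$dw_{e+1}$ is a basis of the span of $dy_{e+1}$ in $\Omega_{H_{e+1}/K}$.
We define $z_{e+1}$ by removing $r_{e+1}$ entries from $z_e$, in such a
way that $(dw_{e+1},dz_{e+1})$ is a basis of $\Omega_{H_{e+1}/K}$. Then
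(iii) holds, and (ii) follows from Lemma \ref{free}(1).

The point of this construction is that $\lambda_1$ is never applied to
$z_e$. The lengths of $z_e$ and $w_e$ are
$$d-\sum_{k\leq e}r_k\qquad\mbox{and}\qquad\sum_{k\leq e}r_kp^{e-k}\,.$$
Hence $\sum_kr_k\leq d$, and
\begin{equation}\label{alpha}
\alpha=\sum_{k\geq 0}r_kp^{-k}
\end{equation}
belongs to $\mathcal{E}_d$.

Fix any $e$ such that $r_k=0$ for all $k>e$. Then $w_e$ has length
$\alpha p^e$. For $k\geq e$, we have $w_{k+1}=\lambda_1w_k$, and $z_k$ is
a fixed tuple $z$. We claim that every entry $g$ of $y_e$ is algebraic
over $K(w_e)$.

Let $L$ be the union of the fields $K(w_k)$, $k\geq e$, and let $H=LH_e$.
The field $H$ contains all the $H_k$. It is finite and separable over
$L(z)$, and $z$ is algebraically independent over $L$. Let $\xi$ be a
tuple of variables of the same length as $z$. By Hensel's lemma, there is
an $L$-homomorphism
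$$\tau:H\rightarrow H[[\xi]]\,,\qquad\tau(z)=z+\xi\,,$$
which is the identity modulo $\xi$. For every $k$, the entries of
$\lambda_kg$ are entries of $y_{e+k}$, so they belong to $H$. Thus
$g=\sum_jt^jg_j^{p^k}$ with $g_j\in H$, and $\tau(g)-g$ has order at
least $p^k$ in $\xi$. It follows that $\tau(g)=g$. By (ii), there is a
non-zero polynomial $P$ over $K(w_e)$ with $P(z,g)=0$. Applying $\tau$,
we find $P(z+\xi,g)=0$, so $P(\xi,g)$ is the zero polynomial in $\xi$.
One of its coefficients gives a non-trivial equation for $g$ over
$K(w_e)$. This proves the claim.

By Lemma \ref{tower}, the tuple $y_e$ defines a morphism
$X_e\rightarrow\A_K^{mp^e}$, which induces $\lambda_e\circ\varphi$ on
$X_e(K)=X(K)$. Let $Z$ be the closure of its image. Then
$\lambda_e\varphi(X(K))\subset Z(K)$. The function field of $Z$ is
$K(y_e)$. It is separable over $K$, being a subfield of $F_e$, and by the
claim its transcendence degree is $\alpha p^e$. The claim and (ii) also
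show that $z$ is a separating transcendence basis of $H_e$ over $K(y_e)$.

Hence there is an irreducible variety $W$ with function field $H_e$, such
that the inclusions in (i) define a morphism $\pi:W\rightarrow X$, a
smooth morphism $\psi:W\rightarrow Z^{sm}$, and a rational map from $X_e$
to $W$ over $X$. The inverse image of $U$ in $X_e(K)$ is open and
non-empty, so it meets the domain of this rational map. Therefore
$\pi^{-1}(U)$ is a non-empty open subset of $W(K)$, and
$\psi(\pi^{-1}(U))$ is a non-empty open subset of $Z^{sm}(K)$. Finally,
$\Lambda_e\circ\psi=\varphi\circ\pi$, so this subset is contained in
$\lambda_e\varphi(U)$.
\end{proof}

Formula (\ref{alpha}) is easy to use in practice. As an example, take
$$\varphi:\A^3_K\rightarrow\A^2_K:(x,y,z)\mapsto(x,\,y^p+xz^{p^2})\,.$$
Its differential has rank $r_0=1$. Write
$\lambda_1x=(x_0,\ldots,x_{p-1})$. Applying $\lambda_1$ to the second
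component, we get
$$(y+x_0z^p,\,x_1z^p,\,\ldots,\,x_{p-1}z^p)\,,$$
so that $r_1=1$. Since $\lambda_1(x_1z^p)=z\lambda_1(x_1)$, the next step
gives $r_2=1$. Thus $\alpha=1+p^{-1}+p^{-2}$.

We can now prove the asymptotic formula. The case $U=X(K)$ covers all
non-empty diophantine subsets of $\OO^m$.

\begin{theorem}\label{main}
Let $X$ be a variety of dimension at most $d$, let
$\varphi:X\rightarrow\A^m_K$ be a morphism, and let $U$ be a non-empty
open subset of $X(K)$ such that $S=\varphi(U)$ is contained in $\OO^m$.
There are an $\alpha\in\mathcal{E}_d$, a power $Q$ of $p$, and a function
$c:\N\rightarrow\R_{>0}$ of period $Q$, such that
$$N_n(S)=(c(n)+o(1))\,q^{\alpha n}\,.$$
The $\alpha$-dimensional Hausdorff measure of $S$ is positive and finite.
Conversely, every $\alpha\in\mathcal{E}_d$ with $\alpha\leq m$ occurs for
a polynomial map on $U=\OO^d$.
\end{theorem}
\begin{proof}
The set $X(K)$ is a finite union of sets $Y_i(K)$, where the $Y_i$ are
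locally closed subvarieties of $X$ which are charts. This follows by
Noetherian induction, because the Zariski closure of $X(K)$ has a dense
smooth locus. We discard the $Y_i$ that do not meet $U$.

Apply Theorem \ref{rank} to each $Y_i$, with a common value of $e$. We
get numbers $\alpha_i\in\mathcal{E}_d$ and varieties $Z_i$. Put
$$Q=p^e\,,\qquad\alpha=\max_i\alpha_i\,,\qquad D=\alpha Q\,,\qquad
Z=\bigcup_iZ_i\,.$$
The variety $Z$ has dimension $D$ and a dense smooth locus, and
$\lambda_eS\subset Z(K)\cap\OO^{mQ}$. For $0\leq a<Q$, Lemma \ref{limit}
shows that $q^{-Dn}N_n(\sigma_a\lambda_eS)$ has a finite limit $\mu_a$.
By Theorem \ref{rank} and Lemma \ref{hensel}, applied to some $Z_i$ of
dimension $D$, the set $\lambda_eS$ contains an isometric copy of
$t^k\OO^D$ for some $k$. As $\sigma_a$ is bi-Lipschitz, $\mu_a$ is
positive. Lemma \ref{transform} now gives the asymptotic formula, with
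$c(a)=\mu_aq^{D-\alpha a}$.

The bound $N_n(S)=O(q^{\alpha n})$ shows that the $\alpha$-dimensional
Hausdorff measure of $S$ is finite. By (\ref{holder}), the set $S$
contains a bi-Lipschitz copy of $\OO^D$ with the metric $|x-x'|^Q$. For
this metric, the Hausdorff measure of dimension $D/Q$ is the Haar
measure, so it is positive. The converse follows from (\ref{addcount}).
\end{proof}

\section{The error term}
To use the second part of Lemma \ref{limit}, we must control Greenberg's
constant when the equations depend on parameters. Polynomials in the
parameters do not suffice for this. Consider the equation $x^p=y$, with
$y=a^p+t^{pk+1}$. It has no solution, but it has one modulo $t^{pk+1}$.
Given finitely many non-zero polynomials in $y$, we can choose $a\in\OO$
such that their orders stay bounded as $k$ tends to infinity.

It turns out that polynomials in $\lambda_ey$ do suffice. Let
$\mathcal{P}$ be the ring of functions on $\OO^m$ of the form
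$\Delta\circ\lambda_e$, where $e\in\N$ and $\Delta$ is a polynomial over
$\OO$. Finitely many of them can be written with a common, and
arbitrarily large, value of $e$. For a finite subset $\mathcal{D}$ of
$\mathcal{P}$ and $y\in\OO^m$, we put
$$\delta_{\mathcal{D}}(y)=\max\big(\{0\}\cup
\{\ord g(y)\,|\,g\in\mathcal{D},\ g(y)\neq 0\}\big)\,.$$
The proof of the next theorem follows the ultraproduct method of
\cite{BDLD} and \cite{MB}.

\begin{theorem}\label{approx}
Let $f(y,x)$ be a finite tuple of polynomials over $\OO$, in $m+s$
variables. There are a finite subset $\mathcal{D}$ of $\mathcal{P}$ and a
constant $C$ with the following property. If $y\in\OO^m$, $x\in\OO^s$ and
$n\geq 1$ satisfy
$$\ord f(y,x)\geq C\,(n+\delta_{\mathcal{D}}(y))\,,$$
then there is an $x'\in\OO^s$ with $f(y,x')=0$ and $x'\equiv x$ mod
$t^n$.
\end{theorem}
\begin{proof}
Suppose not, and choose a counterexample $(y,x,n)$ for each pair
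$(\mathcal{D},C)$. These pairs form a directed set. Take an ultrafilter
on it that contains all final segments. Let $K^*$ be the corresponding
ultrapower of $K$. It is henselian, with valuation ring $\OO^*$ and value
group $\Z^*$, and the maps $\lambda_e$ extend to it. We denote the
ultraproduct of the counterexamples again by $(y,x,n)$.

Let $E$ be the subfield of $K^*$ generated over $K$ by the entries of all
the $\lambda_ey$. It is the fraction field of
$\{g(y)\,|\,g\in\mathcal{P}\}$. Each of these entries, and each element
of $K$, belongs to $E^{(p)}(t)$. Hence $E=E^{(p)}(t)$.

Let $\Gamma$ be the smallest convex subgroup of $\Z^*$ that contains $n$
and $\ord(E^\times)$. For any $g_1,\ldots,g_k\in\mathcal{P}$ that do not
vanish at $y$, and any $C\in\N$, our choice of ultrafilter gives
$$\ord f(y,x)\geq C\,(n+\max_i\ord g_i(y))\,.$$
So $\ord f(y,x)$ exceeds every element of $\Gamma$.

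Let $R\supset\OO^*$ be the ring of the coarser valuation
$K^{*\times}\rightarrow\Z^*/\Gamma$, with maximal ideal $\mathfrak{m}$
and residue field $\kappa$. The ring $R$ is henselian and contains $E$.
The residue $\bar{x}$ of $x$ satisfies $f(y,\bar{x})=0$ in $\kappa$. The
field $\kappa$ carries a valuation with value group $\Gamma$, for which
$t$ has minimal positive value. So $t$ is not a $p$-th power in $\kappa$.
Since $E^{1/p}=E(t^{1/p})$, it follows that $\kappa$ is separable over
$E$.

Thus $E(\bar{x})$ has a separating transcendence basis over $E$. Lift
this basis arbitrarily to $R$, and then lift a primitive element of the
remaining separable extension by Hensel's lemma. We obtain an
$E$-homomorphism $E(\bar{x})\rightarrow R$, which reduces to the
inclusion modulo $\mathfrak{m}$. Let $x'$ be the image of $\bar{x}$. Then
$f(y,x')=0$, and the entries of $x'-x$ lie in $\mathfrak{m}$, so they
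have order greater than $n$. By {\L}o\'s's theorem, this contradicts the
choice of the counterexamples.
\end{proof}

\begin{theorem}\label{error}
In the situation of Theorem \ref{main}, suppose that $U$ is compact.
Then there is an $\eta>0$ such that
$$N_n(S)=c(n)\,q^{\alpha n}+O(q^{(\alpha-\eta)n})\,.$$
In particular, this holds for the image of the integral points of an
affine variety under a polynomial map with coefficients in $\OO$.
\end{theorem}
\begin{proof}
The set $U$ is a finite union of pieces, each of which is the set of
$K$-points of an affine variety lying in a ball. Rescaling, clearing
denominators, and multiplying the equations of the pieces, we can write
$$S=\{y\in\OO^m\,|\,f(y,x)=0\ \mbox{for some}\ x\in\OO^s\}\,,$$
with $f$ defined over $\OO$. Take $\mathcal{D}$ as in Theorem
\ref{approx}. In the proof of Theorem \ref{main}, choose $e$ so large
that the elements of $\mathcal{D}$ have the form
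$\Delta_j\circ\lambda_e$. Let $Z'$ be the union of the intersections
$Z_i\cap\{\Delta_j=0\}$, over all pairs $(i,j)$ such that $\Delta_j$ does
not vanish identically on $Z_i$. Its dimension is less than $D$.

We show that $\lambda_eS$ is saturated away from $Z'$. Let
$z\in\lambda_eS$ be $b$-far from $Z'$, and let $z'\in Z(K)$ be congruent
to $z$ modulo $t^k$, with $k\geq b$. Then $z'$ is also $b$-far from $Z'$.
Choose $i$ with $z'\in Z_i(K)$. For each $j$, either $\Delta_j$ vanishes
on $Z_i$, or Greenberg's theorem for $Z_i\cap\{\Delta_j=0\}$ gives
$\ord\Delta_j(z')\leq Cb$. Hence $y'=\Lambda_ez'$ satisfies
$\delta_{\mathcal{D}}(y')\leq Cb$. The point $y=\Lambda_ez$ belongs to
$S$, so $f(y,x)=0$ for some $x\in\OO^s$. Since $y'\equiv y$ mod $t^k$, we
have $\ord f(y',x)\geq k$. If $k$ exceeds a fixed multiple of $b$,
Theorem \ref{approx} with $n=1$ shows that $y'\in S$, as required.

The linear maps $\sigma_a$ and $t\sigma_a^{-1}$ have coefficients in
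$\OO$. So $\sigma_a\lambda_eS$ is saturated away from $\sigma_aZ'$ in
$\sigma_aZ$, and we conclude by Lemmas \ref{limit} and \ref{transform}.
\end{proof}

Summing over $n$, we find the dominant poles of the Poincar\'e series.

\begin{corollary}
If $U$ is compact, the series
$$P_S(T)-\frac{\sum_{a=0}^{Q-1}c(a)q^{\alpha a}T^a}{1-q^{\alpha Q}T^Q}$$
converges for $|T|<q^{-\alpha+\eta}$.
\end{corollary}

We do not know whether Theorem \ref{error} holds without the compactness
assumption.

\section{Diophantine definitions}
The existential rank of a diophantine set is the least number of
quantifiers in an existential ring formula, with parameters in $K$, that
defines it. It was studied by Daans, Dittmann and Fehm \cite{DDF}, who
obtain lower bounds in characteristic $p$ from tuples of $p$-th powers.
Theorem \ref{main} gives a lower bound in terms of the digits of the
Hausdorff dimension, which is sharp already for subsets of the line.

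\begin{corollary}
For every $d\geq 1$, the subset
$$S_d=\Big\{\sum_{i=1}^dt^{p^{i-1}}x_i^{p^i}\,\Big|\,
x_1,\ldots,x_d\in K\Big\}$$
of $K$ has existential rank exactly $d$.
\end{corollary}
\begin{proof}
The progressions $p^{i-1}+p^i\Z$ are pairwise disjoint. So $S_d\cap\OO$
is one of the sets of Section \ref{additive}, with exponent
$\alpha=p^{-1}+\ldots+p^{-d}<1$. A definition with $s$ quantifiers
exhibits $S_d$ as the projection of the $K$-points of a constructible
subset of $\A^{s+1}_K$. If this subset had dimension $s+1$, then $S_d$
would be cofinite in $K$, which is impossible since $\alpha<1$. So it is
a disjoint union of varieties of dimension at most $s$. Theorem
\ref{main}, applied to the inverse image of $\OO$, gives
$\alpha\in\mathcal{E}_s$. The digit sum of $\alpha$ is $d$, so $s\geq d$.
\end{proof}

Finally, the periodicity in Theorem \ref{main} tells us which
restrictions on the support of a power series are diophantine.

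\begin{corollary}
Let $I$ be a subset of $\N$. The set $S_I$ of power series
$\sum_{i\in I}a_it^i$, $a_i\in\F_q$, is diophantine if and only if $I$ is
eventually periodic, with period a power of $p$.
\end{corollary}
\begin{proof}
We have $N_n(S_I)=q^{k_n}$, where $k_n$ is the number of elements of $I$
less than $n$. If $S_I$ is diophantine, Theorem \ref{main} shows that the
integers $k_{n+Q}-k_n$ converge. So they are eventually constant, which
means that $I$ eventually has period $Q$. Conversely, if $I$ eventually
has period $Q=p^e$, then $S_I$ is the sum of a finite set and finitely
many sets $t^a\OO^{(Q)}$. This is diophantine, because $\OO$ is the set
of $y\in K$ for which $x^2+x=ty^2$ has a solution in $K$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ans} S.~Anscombe, \emph{On lambda functions in henselian and
separably tame valued fields}, preprint, 2025.
\bibitem{BDLD} J.~Becker, J.~Denef, L.~Lipshitz and L.~van den Dries,
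\emph{Ultraproducts and approximation in local rings I}, Invent. Math.
\textbf{51} (1979), 189--203.
\bibitem{DDF} N.~Daans, P.~Dittmann and A.~Fehm, \emph{Existential rank
and essential dimension of diophantine sets}, arXiv:2102.06941.
\bibitem{Delon} F.~Delon, \emph{Id\'eaux et types sur les corps
s\'eparablement clos}, M\'em. Soc. Math. France \textbf{33} (1988).
\bibitem{Denef} J.~Denef, \emph{The rationality of the Poincar\'e series
associated to the $p$-adic points on a variety}, Invent. Math.
\textbf{77} (1984), 1--23.
\bibitem{DL} J.~Denef and F.~Loeser, \emph{On some rational generating
series occuring in arithmetic geometry}, arXiv:math/0212202.
\bibitem{DK} L.~van den Dries and F.-V.~Kuhlmann, \emph{Images of
additive polynomials in $\F_q((t))$ have the optimal approximation
property}, Canad. Math. Bull. \textbf{45} (2002), 71--79.
\bibitem{Gr} M.~J.~Greenberg, \emph{Rational points in Henselian discrete
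valuation rings}, Publ. Math. IH\'ES \textbf{31} (1966), 59--64.
\bibitem{Kato} K.~Kato, \emph{Duality theories for the $p$-primary
\'etale cohomology I}, in: Algebraic and topological theories,
Kinokuniya, Tokyo, 1986, 127--148.
\bibitem{MB} L.~Moret-Bailly, \emph{An extension of Greenberg's theorem
to general valuation rings}, Manuscripta Math. \textbf{139} (2012),
153--166.
\bibitem{Ng1} K.~H.~Nguyen, \emph{Uniform rationality of the Poincar\'e
series of definable, analytic equivalence relations on local fields},
arXiv:1610.07952.
\bibitem{Ng2} K.~H.~Nguyen, \emph{Uniform estimate of Lang--Weil type for
counting points of schemes over finite rings}, arXiv:2610.01748.
\bibitem{Oes} J.~Oesterl\'e, \emph{R\'eduction modulo $p^n$ des
sous-ensembles analytiques ferm\'es de $\Z_p^N$}, Invent. Math.
\textbf{66} (1982), 325--341.
\bibitem{Serre} J.-P.~Serre, \emph{Quelques applications du th\'eor\`eme
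de densit\'e de Chebotarev}, Publ. Math. IH\'ES \textbf{54} (1981),
123--201.
\bibitem{Veys} W.~Veys, \emph{Reduction modulo $p^n$ of $p$-adic
subanalytic sets}, Math. Proc. Cambridge Philos. Soc. \textbf{112}
(1992), 483--486.
\end{thebibliography}
\end{document}
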